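\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}

\title{Level repulsion on flat surfaces of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove linear level repulsion, up to logarithmic factors, for the Laplacian on a family of flat surfaces with conical points. Take a translation surface of genus two which covers a torus, and consider the eigenfunctions that are invariant under the hyperelliptic involution and orthogonal to those of the torus. For almost every affine image of the surface, the proportion of spacings below $s$ near the $N$th eigenvalue is $O(s^2\log^7N)$, and
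$$E_{j+1}-E_j\geq j^{-1/2}(\log j)^{-3}$$
for all large $j$. Poisson statistics would give a proportion of order $s$, and spacings as small as $j^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a translation surface of genus two. It has one conical point of angle $6\pi$ or two of angle $4\pi$, and its hyperelliptic involution $\iota$ has the form $z\mapsto c-z$ in flat coordinates $z=x+iy$. We call $X$ a \emph{torus cover} if the periods of $dz$ form a lattice $\Gamma$. Then $X$ is a branched cover of $\C/\Gamma$ of some degree $d\geq2$. The simplest example consists of two copies of a flat torus glued crosswise along a slit. Square-tiled surfaces give further examples, so torus covers are dense among all surfaces of genus two.

A function on $X$ is \emph{even} if it is invariant under $\iota$, and \emph{new} if its sum over each fibre of the covering vanishes. For $m=(m_1,m_2)$ in the open unit disc, let $\Delta_m$ be the Friedrichs extension of
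$$
-(1+m_1)\partial_x^2-2m_2\,\partial_x\partial_y-(1-m_1)\partial_y^2 .
$$
Up to constant factors, these are the Laplacians of all the affine images of $X$. They preserve the even new functions, and we denote their eigenvalues on this space by $E_1(m)\leq E_2(m)\leq\cdots$. We have $E_j(m)\asymp j$, so the mean spacing is of order one. We shall prove the following.

\begin{thm}\label{ThmAE}
Let $X$ be a torus cover of genus two. For almost every $m$:

(i) $E_{j+1}-E_j\geq j^{-1/2}(\log j)^{-3}$ for all large $j$;

(ii) for all large $N$ and all $0<s\leq1$,
$$
\#\{N<j\leq 2N:\ E_{j+1}-E_j\leq s\}\leq C\,N s^2(\log N)^7 .
$$
\end{thm}

The exponent $2$ in (ii) is the one given by a spacing density that vanishes linearly at zero. Integrable systems behave differently. Almost every flat torus has Poisson pair correlation \cite{Sar}, and for almost every rectangle the smallest of the first $N$ spacings is $N^{-1+o(1)}$ \cite{BBRR}.

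Our main result is an averaged estimate, valid at every scale.

\begin{thm}\label{ThmMain}
Let $X$ be a torus cover of genus two and $M$ a compact subset of the open unit disc. There are $C$ and $\Lambda_0$ such that, for $\Lambda\geq\Lambda_0$ and $0<s\leq1$,
$$
\int_M\#\{j:\ \Lambda\leq E_j(m)\leq2\Lambda,\ E_{j+1}(m)-E_j(m)\leq s\}\,dm
\leq C\Lambda s^2\log^4(\Lambda/s).
$$
\end{thm}

To deduce Theorem \ref{ThmAE}, let $\Lambda$ run over the powers of $2$. Part (i) follows from the Borel--Cantelli lemma with $s=\Lambda^{-1/2}(\log\Lambda)^{-11/4}$. For (ii), divide the counting function by $\Lambda s^2\log^7\Lambda$, and sum over $\Lambda$ and over dyadic $s\in[\Lambda^{-1},1]$. The sum is integrable on $M$, hence finite almost everywhere. Smaller values of $s$ are covered by (i).

\begin{rem}
Level repulsion in pseudointegrable systems was observed numerically by Richens and Berry \cite{RB}. Berry and Wilkinson \cite{BW} related its linear form to isolated degeneracies in two-parameter families. There is now extensive numerical and heuristic evidence for `intermediate' statistics with linear repulsion \cite{BGS,Wie,Bog,LB}. Repulsion estimates are known for random matrices, where many independent variables are available \cite{ESY}. For flat surfaces and polygons, the closest rigorous results we know concern generic simplicity of the spectrum \cite{HJ}. We are not aware of an earlier proof of high-energy level repulsion for Laplacians depending on finitely many parameters.
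\end{rem}

\begin{rem}
The starting point of this note is the theorem of Hassell, Hillairet and Marzuola \cite{HHM}, that eigenfunctions on a flat surface cannot avoid a neighbourhood of the conical points. In genus two, a pair of close eigenvalues produces a quasimode which is hardly diffracted by the conical points at all. We prove that such quasimodes are rare. The use of a deformation parameter follows Hassell \cite{Has}, and the splitting off of the torus spectrum appears in \cite{Hil}.
\end{rem}

\begin{rem}
Because of the logarithms, we obtain no limiting spacing law at fixed $s$, and we do not prove a matching lower bound. Both parameters $m_1,m_2$ are needed. Thus the theorems do not apply to the symmetric barrier billiards themselves, whose unfoldings are slit tori but fill only a curve in the disc. The covering hypothesis is used only in Lemma \ref{LemGram}, to exclude plane waves.
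\end{rem}

The proof has an operator-theoretic step and a geometric step. In Section \ref{two} we write the eigenvalue problem in terms of two bounded operators whose commutator has rank at most two. We also state a lower bound for a determinant formed from the second derivatives of a quasimode. In Section \ref{three} we bound the same determinant from above, on average, by repeated use of the Hilbert transform, and deduce Theorem \ref{ThmMain}. The lower bound is proved in Section \ref{four}.

\section{Affine deformations, a commutator and a determinant}\label{two}

Let $X_0$ be $X$ with its conical points removed, and let $H^1$ be the space of $L^2$ functions with $L^2$ gradient on $X_0$. Recall that $C_c^\infty(X_0)$ is dense in $H^1$, and that the domain of $\Delta_m$ consists of the $u\in H^1$ with $\Delta_mu\in L^2(X_0)$. Put
$$
\partial=\partial_x-i\partial_y,\qquad \bar\partial=\partial_x+i\partial_y,\qquad \Delta=\Delta_0=-\partial\bar\partial .
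$$
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the inner product and norm of $L^2$. Let $\HH$ be the space of even $H^1$ functions of mean zero, with inner product $(u,v)=\langle\nabla u,\nabla v\rangle$ and norm $\|\cdot\|$.

Integration by parts shows that $\partial$ and $\bar\partial$ are isometries from $\HH$ into the odd $L^2$ functions. They are onto. Indeed, if an odd $h$ is orthogonal to $\partial\HH$, then $\bar\partial h=0$ on $X_0$, so $h\,dz$ extends to a holomorphic $1$-form on $X$. All such forms are anti-invariant under $\iota$, as is $dz$. Hence $h$ is also even, and $h=0$. The case of $\bar\partial$ follows by conjugation. We can therefore define on $\HH$
$$
S=\partial^{-1}\bar\partial,\qquad B_0=1,\qquad B_1=\frac{S+S^*}2,\qquad B_2=\frac{S-S^*}{2i},\qquad K=\Delta^{-1}.
$$
The operator $S$ is unitary and satisfies $\overline{Su}=S^*\bar u$. The $B_i$ are self-adjoint and commute. Their quadratic forms are those of
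$$
D_0=\Delta,\qquad D_1=-\partial_x^2+\partial_y^2,\qquad D_2=-2\partial_x\partial_y ,
$$
while $(Ku,v)=\langle u,v\rangle$. Thus $\Delta_mu=Eu$ is equivalent to
\begin{equation}\label{pencil}
(1+m_1B_1+m_2B_2)u=EKu .
\end{equation}

Unitary operators like $S$ were used by Forni \cite{For}, and the intertwining of self-adjoint extensions by $\bar\partial$ by Hillairet and Kokotov \cite{HK}. A low rank structure similar to the following one occurs in Bogomolny's matrix model of the barrier billiard \cite{Bog}.

\begin{lem}\label{LemRank}
There is a bounded linear map $a:\HH\to\C^2$ such that
$$
([K,S]u,v)=\det\big(a(u),a(\bar v)\big).
$$
\end{lem}

\begin{proof}
Both $K$ and $S$ are symmetric for the bilinear form $(u,\bar v)$, so the form $([K,S]u,\bar v)$ is alternating. It remains to show that $[K,S]$ has rank at most two.

Let $u$ be a finite combination of eigenfunctions of $\Delta$ in $\HH$, and put $\phi=Ku$. Suppose that $\bar\partial^2\phi\in H^1$. On $X_0$ we have $\Delta S\phi=-\bar\partial^2\phi$. So $S\phi$ is in the domain of $\Delta$, and $\Delta S\phi\in\HH$. Since $\partial\Delta S\phi=\bar\partial u$, we get $\Delta S\phi=Su$, which says that $[K,S]u=0$.

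Near a conical point of angle $2\pi n$, an eigenfunction is a series of terms $J_\alpha(\kappa r)e^{\pm i\alpha\varphi}$ with $\alpha\in\frac1n\Z_{\geq0}$. The operator $\bar\partial^2$ sends such a term to $\kappa^2J_{\alpha\pm2}(\kappa r)e^{\pm i(\alpha\pm2)\varphi}$. This belongs to $H^1$ unless the sign is negative and $\alpha\in(0,2)\setminus\Z$. In that case only the leading term $r^{\alpha-2}e^{-i(\alpha-2)\varphi}$ fails to be in $H^1$. Each such $\alpha$ thus imposes one linear condition on $u$.

If there is one conical point, $\iota$ acts near it as the rotation by $3\pi$, and evenness leaves only $\alpha=2/3$ and $4/3$. If there are two, then $\alpha=1/2$ or $3/2$, and $\iota$ exchanges the two points. In both cases there are two conditions. The lemma follows by density.
\end{proof}

We measure the angular spread of $u\in\HH$ by
$$
\nu(u)=\min_{|\lambda|=1}\|(S-\lambda)u\|=2\min_{|e|=1}\|\partial_eu\|_2 ,
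$$
where $\partial_e$ is the derivative in the direction $e\in\R^2$.

From now on $\Lambda=k^2$ is large, $m\in M$, $E\in[\Lambda/2,2\Lambda]$ and $0<s\leq2$. Constants are independent of these quantities. A \emph{doublet} at $(m,E)$ is a complex linear combination of two orthogonal real even new eigenfunctions of $\Delta_m$ with eigenvalues in $[E,E+s]$.

Let $U_\delta$ be the $\delta$-neighbourhood of the conical points, where a small $\delta$ will be fixed in Section \ref{four}. Choose finitely many real $\chi_l\in C_c^\infty(X_0)$, each nonzero exactly on a small flat disc that meets $X\setminus\overline{U_\delta}$. We require $\sum\chi_l^2\leq1$, with equality outside $U_\delta$. Let $\Xi$ be the set of pairs $\xi=(l,\zeta)$ with $\zeta\in\R^2$, equipped with Lebesgue measure on each sheet. Let $\hat u(\xi)$ be the unitary Fourier transform of $\chi_lu$ at $\zeta$, in a flat coordinate. Put
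$$
\rho(\xi,\xi')=1+\min_\pm|\zeta\pm\zeta'|,\qquad \rho_{ij}=\rho(\xi_i,\xi_j).
$$
Let $\EE$ be the ellipse on which the symbol of $\Delta_m$ equals $E$. Let $\Xi_k=\{|\zeta|\leq C_0k\}$, where $C_0$ is such that $\EE\subset\{|\zeta|\leq C_0k/2\}$. Finally, define
$$
\DD_u(\xi_1,\xi_2,\xi_3)=\det\big[\widehat{D_iu}(\xi_j)\big]_{0\leq i\leq2,\,1\leq j\leq3},
\qquad
\GG(u)=\int_{\Xi_k^3}\frac{|\DD_u|^2}{\rho_{12}^2\,\rho_{13}^2}.
$$
This determinant vanishes when $u$ is a plane wave. The next proposition says that doublets stay away from this situation.

\begin{prop}\label{PropLower}
If $\delta$ is small enough, there is $c>0$ such that for large $k$ every doublet with $\|u\|=1$ satisfies
$$
\GG(u)\geq c\,\big(1+k^2\nu(u)^2\big).
$$
\end{prop}

\section{Proof of the main theorem}\label{three}

We begin with an abstract inequality. The identity behind it is a version of the orthogonality relations of multiparameter spectral theory \cite{Atk}. Exterior products carry the inner product given by the Gram determinant.

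\begin{prop}\label{PropUpper}
Let $T$ be a bounded self-adjoint operator and $S$ a unitary operator on a separable Hilbert space, and define $B_0,B_1,B_2$ from $S$ as above. Let $\LL$ be a subspace such that $([T,S]w,w')=0$ for all $w,w'\in\LL$. For $p\in\R^3$ put
$$
P_p=T-p_0-p_1B_1-p_2B_2 .
$$
Suppose that $w:\Sigma\to\LL$ and $\lambda:\Sigma\to\C$ are measurable on a bounded set $\Sigma\subset\R^3$, and that
$$
\|w(p)\|\leq C_1,\qquad\|P_pw(p)\|\leq C_1\sigma,\qquad\|(S-\lambda(p))w(p)\|\leq C_1\nu .
$$
Then $\Omega=w\wedge B_1w\wedge B_2w$ satisfies, for every $\Theta$ in the third exterior power,
$$
\int_\Sigma|(\Omega(p),\Theta)|^2\,dp\leq C\sigma^3\nu^2\|\Theta\|^2,
$$
where $C$ depends only on $C_1$.
\end{prop}

\begin{proof}
Extend $w$ by zero and put $f=P_pw$. A prime denotes evaluation at $p'$. The matrix $G_{ij}=(B_iw,B_jw')$ is symmetric. Since $([T,B_i]w,w')=0$, we have
$$
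\sum_j(p_j-p_j')G_{ij}=(B_iw,f')-(f,B_iw').
$$
Let $\Omega_r=B_0w\wedge\dots\wedge B_rw$, so that $\Omega_2=\Omega$. Let $\Psi_{r,j}$ be the same product with $B_jw$ replaced by $f$. If $j\leq r$ and $p_i=p_i'$ for all $i>r$, Cramer's rule and the symmetry of $G$ give
\begin{equation}\label{CD}
(p_j-p_j')(\Omega_r,\Omega_r')=(\Omega_r,\Psi_{r,j}')-(\Psi_{r,j},\Omega_r').
\end{equation}

For a vector-valued function $\Phi$ on $\R^3$, put $[\Phi]_0=\sup\|\Phi\|$. For $1\leq j\leq3$, let $[\Phi]_j$ be the least constant such that
$$
\Big\|\int b\,\Phi\,dp_0\cdots dp_{j-1}\Big\|\leq[\Phi]_j\,\|b\|_{L^2(\R^j)}
$$
for all scalar functions $b$ and all values of the remaining variables. We use two rules:
\begin{equation}\label{rules}
[\Phi\wedge g]_j\leq C[\Phi]_j[g]_0,\qquad
[\Omega_r]_{j+1}^2\leq C[\Omega_r]_j[\Psi_{r,j}]_j\quad(j\leq r).
\end{equation}
The first holds for $\Phi\otimes g$, as one sees by expanding $g$ in an orthonormal basis. It therefore holds for $\Phi\wedge g$.

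For the second, fix the $p_i$ with $i>j$ and take $b\in L^2(\R^{j+1})$. Let $F(p_j)$ and $H(p_j)$ be the integrals of $b\,\Omega_r$ and $b\,\Psi_{r,j}$ over $p_0,\dots,p_{j-1}$. By \eqref{CD},
$$
\Big\|\int F\Big\|^2=\lim_{\epsilon\to0}\iint_{|t-t'|>\epsilon}
\frac{(F(t),H(t'))-(H(t),F(t'))}{t-t'}\,dt\,dt' .
$$
The truncated Hilbert transforms are uniformly bounded on $L^2$, so this is at most $C\|F\|_{L^2}\|H\|_{L^2}$. This proves the second rule.

In any product containing $w$, we may replace $B_1w$ by $(B_1-\operatorname{Re}\lambda)w$ and $B_2w$ by $(B_2-\operatorname{Im}\lambda)w$. As $S$ is normal, these vectors have norm at most $C_1\nu$. Now \eqref{rules} gives, in turn,
\begin{align*}
[w]_1^2&\leq C[w]_0[f]_0\leq C\sigma,\\
[\Omega_1]_2^2&\leq C[\Omega_1]_1[w\wedge f]_1\leq C\sigma^{1/2}\nu\cdot\sigma^{3/2}=C\sigma^2\nu,\\
[\Omega]_2^2&\leq C[\Omega]_1[w\wedge f\wedge B_2w]_1\leq C\sigma^{1/2}\nu^2\cdot\sigma^{3/2}\nu=C\sigma^2\nu^3,\\
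[\Omega]_3^2&\leq C[\Omega]_2[\Omega_1\wedge f]_2\leq C\sigma\nu^{3/2}\cdot\sigma^2\nu^{1/2}=C\sigma^3\nu^2 .
\end{align*}
The last line is the dual form of the assertion.
\end{proof}

We return to $X$. Let $\Sigma(s)$ be the set of $(m,E)\in M\times[\Lambda/2,2\Lambda]$ such that $[E,E+s]$ contains $E_j(m)$ for at least two indices $j$. We shall show that
\begin{equation}\label{goal}
|\Sigma(s)|\leq C\Lambda s^3\log^4(\Lambda/s).
\end{equation}
Put
$$
\sigma=\frac s\Lambda,\qquad p=\frac\Lambda E\,(1,m_1,m_2),\qquad P_p=\Lambda K-p_0-p_1B_1-p_2B_2 .
$$
Then $p$ stays in a fixed bounded set, and $dm\,dE\asymp\Lambda\,dp$.

Given $(m,E)\in\Sigma(s)$, let $V$ be the complex span of two orthogonal real eigenfunctions with eigenvalues in $[E,E+s]$. If $u$ has eigenvalue $E'$, then \eqref{pencil} gives
$$
P_pu=\frac{\Lambda(E-E')}{EE'}\,(1+m_1B_1+m_2B_2)u .
$$
The two eigenfunctions are orthogonal for the form of $\Delta_m$, which is uniformly equivalent to $\|\cdot\|^2$. Hence
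\begin{equation}\label{quasi}
\|P_pu\|\leq C\sigma\|u\|\qquad(u\in V).
\end{equation}
The next lemma finds a weakly diffracted vector in $V$.

\begin{lem}\label{LemPair}
There is a unit vector $u\in V$ with $\Lambda\,|a(u)|\,|a(\bar u)|\leq C\sigma\nu(u)$.
\end{lem}

\begin{proof}
Let $\nu_V=\min_{|\lambda|=1}\|(S-\lambda)|_V\|$, and let $a_-\leq a_+$ be the singular values of $a|_V$. We may assume that $a_->0$. For $u,v\in V$ and any $\lambda$,
$$
\Lambda([K,S]u,v)=((S-\lambda)u,P_pv)-(P_pu,(S-\lambda)^*v).
$$
The space $V$ is invariant under conjugation and $S$ is normal. So Lemma \ref{LemRank} and \eqref{quasi} give
\begin{equation}\label{det}
\Lambda a_-a_+\leq C\sigma\nu_V .
\end{equation}
Choose an orthonormal basis $u_0,u_\perp$ of $V$ with $|a(u_0)|=a_-$. Put $\epsilon=a_-/a_+$ and $\kappa=|(\bar u_0,u_\perp)|$. Then $|a(\bar u_0)|\leq a_-+\kappa a_+$.

Suppose first that $\kappa>\epsilon$. Conjugation and normality give $\|(S-\lambda)\bar u_0\|=\|(S-\lambda)u_0\|$. Expressing $u_\perp$ in terms of $u_0$ and $\bar u_0$, we find $\nu_V\leq C\nu(u_0)/\kappa$. Since $|a(u_0)||a(\bar u_0)|\leq2\kappa a_-a_+$, the vector $u_0$ works by \eqref{det}.

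Suppose next that $\kappa\leq\epsilon$, and put $u_1=\cos(\epsilon/2)u_0+\sin(\epsilon/2)u_\perp$. Both $u=u_0$ and $u=u_1$ satisfy
$$
|a(u)||a(\bar u)|\leq6a_-^2=6\epsilon a_-a_+ .
$$
Let $\lambda_i$ realize the minimum defining $\nu(u_i)$, and let $\nu^*=\max_i\nu(u_i)$. Computing $(Su_0,u_1)$ in two ways gives $|\lambda_0-\lambda_1|\leq C\nu^*$. Hence $\|(S-\lambda_0)u_i\|\leq C\nu^*$ for $i=0,1$, and so $\nu_V\leq C\nu^*/\epsilon$. By \eqref{det}, the vector with the larger spread works.
\end{proof}

Let $u$ be given by the lemma, and choose a dyadic number $\nu$ with
$$
\nu/2\leq\nu(u)+k^{-1}\leq\nu .
$$
There are $O(\log k)$ possible values of $\nu$. Since $|a(u)|$ and $|a(\bar u)|$ are bounded, there is also a dyadic number $\tau$, among $O(\log(\Lambda/s))$ possible values, such that
\begin{equation}\label{tau}
\tau k|a(u)|+\tau^{-1}k|a(\bar u)|\leq C\sqrt{\sigma\nu}.
\end{equation}
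Indeed, if $|a(u)|\geq|a(\bar u)|$, take $\tau\asymp\min\big(1,\sqrt{\sigma\nu}/(k|a(u)|)\big)$. The other case is symmetric.

Cover the range of $p$ by a bounded number of balls of radius $1/10$. Fix one of these balls, with centre $p^0$, and fix $\nu$ and $\tau$. Let $\Sigma$ be the set of $p$ in the ball for which some unit doublet $u$ satisfies the last two displayed conditions. These conditions are closed, so we may choose $u=u(p)$ measurably. To prove \eqref{goal} it suffices to show that
\begin{equation}\label{goal2}
|\Sigma|\leq Cs^3\log^2k .
\end{equation}

Proposition \ref{PropUpper} does not apply directly, because $([K,S]u(p),u(p'))$ need not vanish. We cancel this term by adding an auxiliary system. On $\ell^2(\Z;\C^2)$, let $\tilde S$ be the shift $(\tilde Sg)_n=g_{n-1}$, with real and imaginary parts $\tilde B_1,\tilde B_2$, and put
$$
\tilde T=p^0_0+(p^0_1+2)\tilde B_1+p_2^0\tilde B_2+\tfrac12\mathbf 1_{n\geq0}.
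$$
Then $([\tilde T,\tilde S]g,g')=\frac12\langle g_{-1},g'_0\rangle_{\C^2}$. Define a linear map $a^\dagger:\HH\to\C^2$ by $\det(a(u),a(\bar v))=\langle a(u),a^\dagger(v)\rangle_{\C^2}$, namely
$$
a^\dagger(v)=\big(\,\overline{a_2(\bar v)},\,-\overline{a_1(\bar v)}\,\big).
$$
On $\HH\oplus\ell^2(\Z;\C^2)$ we take the operators $\Lambda K\oplus\tilde T$ and $S\oplus\tilde S$. By Lemma \ref{LemRank}, their commutator vanishes as a form on
$$
\LL=\{(u,g):\ g_{-1}=\tau k\,a(u),\ \ g_0=-2\tau^{-1}k\,a^\dagger(u)\}.
$$

We now extend $u(p)$ to an element of $\LL$. The operator $\tilde P_p=\tilde T-p_0-p_1\tilde B_1-p_2\tilde B_2$ is a three-term difference operator. Its off-diagonal coefficient is constant and has modulus at least $0.9$. Its diagonal coefficient is constant on each half-line and has modulus at most $0.6$. On each half-line the characteristic roots are therefore unimodular and uniformly distinct. By \eqref{tau}, the solution of $\tilde P_pg=0$ with the values $g_{-1},g_0$ prescribed by $u(p)$ is bounded by $C\sqrt{\sigma\nu}$.

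Multiply this solution by $\phi(n/L)$, where $L=\nu/\sigma\geq1$ and $\phi\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. The result $g(p)$ has the same values at $-1$ and $0$, and
$$
\|g(p)\|\leq C\sqrt{\sigma\nu L}=C\nu,\qquad
\|\tilde P_pg(p)\|\leq C\sqrt{\sigma\nu/L}=C\sigma .
$$
Together with \eqref{quasi}, this shows that $w(p)=(u(p),g(p))$ satisfies the hypotheses of Proposition \ref{PropUpper}.

For $\xi\in\Xi_k$, the functional $v\mapsto\widehat{\Delta v}(\xi)$ has norm at most $Ck$ on $\HH$, and its value at $B_iu$ is $\widehat{D_iu}(\xi)$. Extend it by zero to the second summand. For each point of $\Xi_k^3$ we then have $\DD_{u(p)}=(\Omega(p),\Theta)$, where $\Theta$ is independent of $p$ and $\|\Theta\|\leq Ck^3$. Hence
$$
\int_\Sigma|\DD_{u(p)}(\xi_1,\xi_2,\xi_3)|^2\,dp\leq Ck^6\sigma^3\nu^2=Cs^3\nu^2 .
$$
The integral of $\rho_{12}^{-2}\rho_{13}^{-2}$ over $\Xi_k^3$ is $O(k^2\log^2k)$. Using Proposition \ref{PropLower}, we obtain
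$$
c\,k^2\nu^2|\Sigma|\leq\int_\Sigma\GG(u(p))\,dp\leq Cs^3k^2\nu^2\log^2k .
$$
This proves \eqref{goal2}, and hence \eqref{goal}.

It remains to pass from \eqref{goal} to spacings. If $E_j\in[\Lambda,2\Lambda]$ and $E_{j+1}-E_j\leq s$, then $(m,E)\in\Sigma(2s)$ for all $E\in[E_j-s,E_j]$. Letting $s\to0$ shows that, for almost every $m$, there is no multiple eigenvalue in $[\Lambda,2\Lambda]$. For the indices $j$ with $s/2<E_{j+1}-E_j\leq s$, the intervals $[E_j-s,E_j]$ have bounded overlap. The integral over $M$ of the number of such indices is thus at most
$$
C|\Sigma(2s)|/s\leq C\Lambda s^2\log^4(\Lambda/s).
$$
Summing over $s,s/2,s/4,\dots$ proves Theorem \ref{ThmMain}.

\section{The lower bound for new eigenfunctions}\label{four}

We prove Proposition \ref{PropLower}. In this section the doublet is normalized by $\|u\|_2=1$, so that $\|u\|\asymp k$. With $N=\min_{|e|=1}\|\partial_eu\|_2$, we have to show that
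\begin{equation}\label{lower}
k^{-6}\GG(u)\geq c(1+N^2).
\end{equation}
We first check that the cutoffs $\chi_l$ see most of $u$ and of its derivatives.

\begin{lem}\label{LemMass}
If $\delta$ is small enough then, for large $k$ and every unit vector $e$,
$$
\|u\|_{L^2(U_\delta)}\leq\tfrac13,\qquad
\|\partial_eu\|_{L^2(U_\delta)}\leq\tfrac14\|\partial_eu\|_2+C .
$$
\end{lem}

\begin{proof}
Use polar coordinates for the metric of $\Delta_m$ near a conical point, and fix a small radius $r_0$. Let $h\in L^2$ solve $\Delta_mh=\kappa^2h$ on $0<r<r_0$, with $\kappa\asymp k$. We claim that, for small $r_1$ and large $k$,
\begin{equation}\label{rellich}
\|h\|_{L^2(r<r_1)}\leq\tfrac14\|h\|_{L^2(r<r_0)} .
\end{equation}
Each angular mode $y(r)$ of $h$ solves a Bessel equation of some order $\alpha\geq0$. Only finitely many modes have $\alpha<1$. For these, the Bessel asymptotics give
$$
\int_0^{r_1}|y|^2r\,dr\leq C\frac{r_1}{r_0}\int_0^{r_0}|y|^2r\,dr\qquad(\kappa r_1\geq1).
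$$
If $\alpha\geq1$, square integrability forces $y$ to be a multiple of $J_\alpha(\kappa r)$. Then
$$
2\kappa^2\int_0^r|y(t)|^2t\,dt=r^2|y'|^2+(\kappa^2r^2-\alpha^2)|y|^2 .
$$
Divide by $r$, integrate over $[r_1,r_0/2]$, and sum over these modes. By the interior gradient estimate, the right side is at most $C\kappa^2\|h\|_{L^2(r<r_0)}^2$. So these modes contribute at most $C\|h\|_{L^2(r<r_0)}^2/\log(r_0/2r_1)$ to the mass in $r<r_1$. This proves \eqref{rellich}.

Now $u$, or $\partial_eu$, has the form $h_1+h_2$, where $\Delta_mh_i=\kappa_i^2h_i$ on $X_0$ and $|\kappa_1/\kappa_2-1|\leq Ck^{-2}$. Apply \eqref{rellich} to $h_1(r,\varphi)+h_2(\kappa_1r/\kappa_2,\varphi)$. The gradient estimate with weight $r$ gives $\|r\partial_rh_2\|_{L^2(r<2r_0)}\leq Ck\|h_2\|_2$. The dilation therefore changes $h_2$ by at most $C\|h_2\|_2/k$ in norm. This is $O(1/k)$ for $u$ and $O(1)$ for $\partial_eu$, and the lemma follows.
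\end{proof}

We fix such a $\delta$, also so small that $X\setminus\overline{U_\delta}$ is connected and contains a whole fibre of the covering.

Let $h=u$ or $h=\partial_eu$. The interior gradient estimate gives $\|(\Delta_m-E)(\chi_lh)\|_2\leq Ck(\|h\|_2+1)$, and hence
$$
\|\dist(\zeta,\EE)\,\hat h\|_{L^2(\Xi)}\leq C(\|h\|_2+1).
$$
By Lemma \ref{LemMass}, we can therefore fix $R_0$ so that $\Xi_0=\{\dist(\zeta,\EE)\leq R_0\}$ satisfies
\begin{equation}\label{shell}
\|\hat u\|_{L^2(\Xi_0)}^2\geq\tfrac12,\qquad
\|\widehat{\partial_eu}\|_{L^2(\Xi_0)}\geq\tfrac12\|\partial_eu\|_2-C .
\end{equation}
We shall also use the Leibniz rule in the form
\begin{equation}\label{leib}
\|\widehat{\partial_eh}-i(e\cdot\zeta)\hat h\|_{L^2(\Xi)}\leq C\|h\|_2 .
\end{equation}
This remains true when the $\chi_l$ are replaced by their derivatives. Finally, the geometry of the ellipse gives, for $\xi,\xi'\in\Xi_0$,
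\begin{equation}\label{geom}
1+k^{-1}|\zeta\wedge\zeta'|\asymp\rho(\xi,\xi').
\end{equation}
In particular, if $\zeta_0\in\EE$ and $e\perp\zeta_0$, then $\rho(\xi,\zeta_0)\asymp1+|e\cdot\zeta|$ on $\Xi_0$.

The next lemma is the place where we use that $u$ is new. Given $\zeta_0\in\EE$, put $e'=\zeta_0/|\zeta_0|$, let $e$ be a unit vector perpendicular to $e'$, and define
$$
F_0=k^{-2}\widehat{\partial_{e'}^2u},\qquad
F_1=k^{-1}\widehat{\partial_{e'}\partial_eu},\qquad
F_2=\widehat{\partial_e^2u}.
$$

\begin{lem}\label{LemGram}
For each $R'$ there is $c>0$ with the following property for large $k$. If $|\hat u|^2$ has mass at least $1/200$ on $\mathcal B=\{\xi:|\zeta-\zeta_0|\leq R'\}$, then the Gram matrix of $F_0,F_1,F_2$ in $L^2(\mathcal B)$ is at least $c$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples $u_n$, with centres $\zeta_n$ and $k_n\to\infty$, whose Gram matrices have least eigenvalue tending to zero. We may assume that the parameters $m$, the vectors $\zeta_n/k_n$ and the directions $e$ converge.

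Let $\tilde X\to X$ be the pull-back of the covering $\C\to\C/\Gamma$. It is connected, because $\Gamma$ is the full group of periods. It has a global flat coordinate $z:\tilde X\to\C$ of degree $d$. We compute the Fourier transforms on fixed lifts of the discs, using this coordinate. Writing $\zeta\cdot z$ for the Euclidean scalar product, put
$$
v_n=e^{-i\zeta_n\cdot z}u_n .
$$
After passing to a subsequence, $v_n$ converges weakly in $L^2_{\rm loc}$ to a function $v$, and each deck transformation multiplies $v$ by a nonzero constant. The sum of $v$ over each fibre of $z$ vanishes, since the $u_n$ are new.

The functions $\hat u_n(l,\zeta_n+\cdot)$ converge locally uniformly to $\hat v$, so some $\chi_lv$ is nonzero. In the same way $F_0,F_1,F_2$, translated by $\zeta_n$, converge to nonzero multiples of $\hat v$, $\widehat{\partial_ev}$ and $\widehat{\partial_e^2v}$. A nontrivial combination of these limits vanishes on a ball in each sheet. By analyticity it vanishes identically. Thus
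\begin{equation}\label{ode}
c_0v+c_1\partial_ev+c_2\partial_e^2v=0,\qquad(c_0,c_1,c_2)\neq0,
\end{equation}
on the preimage $Y\subset\tilde X$ of the union of the discs. The set $Y$ is connected.

Next, conjugate the relation $(\Delta_m-E)u_n=O(1)$ by $e^{i\zeta_n\cdot z}$ and divide by $k_n$. Since $\zeta_n\in\EE$, the limit is $\partial_\omega v=0$, where $\omega$ is the limiting normal direction to the ellipse at $\zeta_n$. This direction is not parallel to $e$, because the normal has positive scalar product with $\zeta_n$, uniformly after normalization. Together with \eqref{ode}, this shows that $v$ is locally an exponential polynomial in the flat coordinates. By connectedness, $v=W\circ z$ on $Y$ for a single real analytic function $W$ on $\C$.

Over some open subset of $\C$, the whole fibre of $z$ lies in $Y$. There the vanishing of the fibre sums gives $d\cdot W=0$. Hence $W\equiv0$, and all $\chi_lv$ vanish. This is a contradiction.
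\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLower}]
Let $\mu$ be the measure $|\hat u|^2$ restricted to $\Xi_0$. Its mass lies between $1/2$ and $1$. Let $R$ be a large constant, to be fixed in the first of the two cases below.

\emph{Case 1: $\mu\{\rho(\cdot,\xi)<R\}\leq1/100$ for every $\xi\in\Xi_0$.}
In this case all constants are independent of $R$. Put $I=\iint\rho^2\,d\mu\,d\mu\geq1/4$. There is $\xi'$ with $\int\rho(\cdot,\xi')^2d\mu\leq2I$. For $e\perp\zeta'$ we have $|e\cdot\zeta|\leq\rho(\xi,\xi')$. So \eqref{shell} and \eqref{leib} give $N\leq C(\sqrt I+1)$, and hence $I\geq c(1+N^2)$.

Let $Q\subset\Xi_0^3$ be the set of triples with all $\rho_{ij}\geq R$, and put $\rho^*=\max\rho_{ij}$. By the hypothesis of this case, the pairs with $\rho\geq R$ contribute at least half of $I$. Each such pair is completed to a triple in $Q$ by a set of points of mass at least $1/2-2/100$. Thus
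\begin{equation}\label{main1}
\int_Q(\rho^*)^2\,d\mu^{\otimes3}\geq c(1+N^2).
\end{equation}

The determinant of the symbols of $D_0,D_1,D_2$ at $\zeta_1,\zeta_2,\zeta_3$ is a nonzero constant times
$$
\mathcal V=(\zeta_1\wedge\zeta_2)(\zeta_1\wedge\zeta_3)(\zeta_2\wedge\zeta_3).
$$
By the Leibniz rule, $\DD_u$ is a nonzero constant times $\mathcal V\,\hat u(\xi_1)\hat u(\xi_2)\hat u(\xi_3)$, plus finitely many error terms. In each error term $\mathcal V$ is differentiated at least once, and the cutoffs are replaced by derivatives of order at most two. Write $\Pi=\rho_{12}\rho_{13}\rho_{23}$. For large $R$, \eqref{geom} shows that on $Q$
$$
|\mathcal V|\geq ck^3\Pi,\qquad|\partial^\beta\mathcal V|\leq Ck^3\Pi/R\quad(\beta\neq0).
$$
Since $|\DD_u|$ is symmetric, $3\GG(u)\geq\int_Q|\DD_u|^2(\rho^*/\Pi)^2$. Therefore
$$
k^{-3}\GG(u)^{1/2}\geq c\Big(\int_Q(\rho^*)^2d\mu^{\otimes3}\Big)^{1/2}
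-\frac CR\Big(\int(\rho^*)^2d\tilde\mu^{\otimes3}\Big)^{1/2}.
$$
Here $\tilde\mu$ is the sum of the measures defined like $\mu$ from the derivatives of the $\chi_l$ of order at most two. It has bounded mass.

Take $e$ with $\|\partial_eu\|_2=N$, and $\zeta_0\in\EE$ perpendicular to $e$. By \eqref{leib} and \eqref{geom}, $\int\rho(\cdot,\zeta_0)^2d\tilde\mu\leq C(1+N^2)$. The triangle inequality gives the same bound for $\int(\rho^*)^2d\tilde\mu^{\otimes3}$. In view of \eqref{main1}, we obtain \eqref{lower} once $R$ is fixed large enough.

\emph{Case 2: the hypothesis of Case 1 fails for this $R$.}
Then there is $\zeta_0\in\EE$ to which Lemma \ref{LemGram} applies, with $R'=R+R_0$. Changing the basis of second order operators shows that $|\DD_u|$ is a constant multiple of $k^3|\det F_i(\xi_j)|$.

Restrict $\xi_1,\xi_2$ to $\mathcal B$, and expand this determinant along the column of $\xi_3$. The three minors have Gram matrix in $L^2(\mathcal B^2)$ equal, up to transposition, to twice the adjugate of the Gram matrix of the $F_i$. By Lemma \ref{LemGram} it is bounded below. Also $\rho_{12}\leq C$ and $\rho_{13}\leq C\rho(\xi_3,\zeta_0)$. Hence
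\begin{equation}\label{main2}
k^{-6}\GG(u)\geq c\int_{\Xi_k}\frac{|F_0|^2+|F_1|^2+|F_2|^2}{\rho(\cdot,\zeta_0)^2}.
\end{equation}
The contribution of $\mathcal B$ gives $k^{-6}\GG(u)\geq c$.

Now put $h=\partial_eu$, with $e\perp\zeta_0$, and let $Z=\Xi_0\cap\{\rho(\cdot,\zeta_0)\geq R_1\}$ for a large $R_1$. By \eqref{leib} and \eqref{geom},
$$
\|F_2/\rho(\cdot,\zeta_0)\|_{L^2(Z)}\geq c\|\hat h\|_{L^2(Z)}-C\|h\|_2/R_1,
\qquad\|\hat h\|_{L^2(\Xi_0\setminus Z)}\leq CR_1,
$$
with $c$ and $C$ independent of $R_1$. Fix $R_1$ large enough. Then \eqref{shell} and \eqref{main2} give
$$
k^{-3}\GG(u)^{1/2}\geq c\|h\|_2-C\geq cN-C .
$$
Combined with $k^{-6}\GG(u)\geq c$, this proves \eqref{lower}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Has} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. 171 (2010).
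\end{thebibliography}

\end{document}
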